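\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\newcommand{\R}{\mathbb{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{The Lichnerowicz conjecture in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete, simply connected, noncompact harmonic manifold. Our main result is that if $M$ converges to a symmetric space along one sequence of base points, then $M$ is that symmetric space. Otherwise it converges along some sequence to a nonsymmetric Damek--Ricci space. We deduce the following statements about complete harmonic manifolds.
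\begin{itemize}
\item In dimension $6$, they are flat or locally symmetric of rank one. More generally, the Lichnerowicz conjecture holds in dimension $n$ exactly when there is no nonsymmetric Damek--Ricci space of dimension $n$.
\item In any dimension, they are locally symmetric if their sectional curvature has a negative upper bound.
\item In any dimension, the K\"ahler ones have constant holomorphic sectional curvature.
\end{itemize}
\end{abstract}

\maketitle

\section*{Introduction}

A Riemannian manifold is \emph{harmonic} if, in normal coordinates around any point, the volume density depends only on the distance to that point. Flat spaces and rank one symmetric spaces are harmonic. The assertion that locally there are no other examples goes back to a 1944 paper of A. Lichnerowicz \cite{Lic44} and is known as the Lichnerowicz conjecture.

The conjecture is elementary in dimensions $2$ and $3$. It was proved in dimension $4$ by A. G. Walker \cite{Wal49} and in dimension $5$ by Y. Nikolayevsky \cite{Nik05}. On the other hand, E. Damek and F. Ricci \cite{DR92} found homogeneous counterexamples, the smallest of which has dimension $7$. This leaves dimension $6$, as well as the infinitely many higher dimensions which their construction skips.

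We settle all of these cases for complete manifolds. Instead of classifying the possible curvature tensors at a point, we look at the manifold from infinity, where its geometry simplifies.

\subsection{Harmonic manifolds and their limits}
All Riemannian manifolds below are connected, complete, and of dimension $n\geq 2$. Let $M$ be harmonic and simply connected, and write its volume form in polar coordinates as $\theta(t)\,dt\,dv$. If $M$ is compact, it is a rank one symmetric space by a theorem of Z. I. Szab\'o \cite{Sza90}.

If $M$ is noncompact, then for any points $x_j\in M$, a subsequence of $(M,x_j)$ converges smoothly to a pointed manifold. We call such a manifold a \emph{limit} of $M$. It is again simply connected and harmonic, with the same density $\theta$.

\emph{How much of a harmonic manifold can be recovered from one of its limits?}

We will see that all of it can, when the limit is symmetric.

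\subsection{Applications}
We begin with three consequences.

\textbf{The dimensions in which the conjecture holds:}
The dimensions of the nonsymmetric Damek--Ricci spaces form an explicit set $\mathcal D$, described in the Appendix. The integers $n\geq2$ outside $\mathcal D$ are
$$2,\ 3,\ 4,\ 5,\ 6,\ 8,\ 9,\ 10,\ 17,\ 18,\ 26,\ 33,\ 34,\ \dots$$
and they include all numbers $2^k+1$ and $2^k+2$.

\begin{thm}\label{app1}
Every complete harmonic manifold of dimension $6$ is flat or locally symmetric of rank one. The same statement holds in dimension $n$ if and only if $n\notin\mathcal D$.
\end{thm}

\textbf{Negative curvature:}
Closed harmonic manifolds of negative curvature are locally symmetric, by the dynamical and entropy rigidity theorems of \cite{FL92,BFL92,BCG95}. No compact quotient is in fact needed.

\begin{thm}\label{app2}
A complete harmonic manifold whose sectional curvature is bounded above by a negative constant is locally symmetric of rank one.
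\end{thm}

\textbf{K\"ahler manifolds and the volume density:}
K. Ramachandran and A. Ranjan \cite{RR97} characterized complex hyperbolic space among harmonic manifolds by two assumptions: being K\"ahler, and having the correct density. Either assumption alone forces symmetry.

\begin{thm}\label{app3}
Let $M$ be a complete, simply connected harmonic manifold.
\begin{enumerate}
\item If $M$ is K\"ahler, it has constant holomorphic sectional curvature.
\item If $M$ has the volume density of $\mathbb{C}H^m$, $\mathbb{H}H^2$ or $\mathbb{O}H^2$, it is isometric to that space.
\end{enumerate}
\end{thm}

\subsection{Main result: rigidity of symmetric limits}

\begin{thm}[Main theorem]\label{main}
Let $M$ be a complete, simply connected, noncompact harmonic manifold. If some limit of $M$ is a symmetric space, then $M$ is isometric to it. Otherwise, some limit of $M$ is, up to scaling, a nonsymmetric Damek--Ricci space.
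\end{thm}

In the second case we do not prove that $M$ is isometric to its limit. Thus, for $n\in\mathcal D$, we do not decide whether every harmonic $n$-manifold is locally homogeneous.

\subsection{Related work and comments}
The classical theory is presented in \cite[Chapter 6]{Bes78}. The two closest predecessors of this paper are \cite{Heb06} and \cite{Nik05}, and we rely on both. J. Heber \cite{Heb06} classified the homogeneous harmonic manifolds. Nikolayevsky \cite{Nik05}, besides treating dimension $5$, proved that $\theta$ is an exponential polynomial. His proof starts from the two-point form of the density identity along a geodesic, which is also our basic tool.

A functional equation of the same shape governs holomorphic isometries between bounded symmetric domains, whose algebraicity is a theorem of N. Mok \cite{Mok12}. Proposition \ref{algebraic} is an analogue of that theorem. Bounding the variation of a function by counting preimages, as we do in Section \ref{sec2}, is a standard device of tame geometry \cite{YC04}.

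The cubic curvature identities that we use are classical. We take them in the form given by T. Arias-Marco and D. Schueth \cite{AMS12}, who used them to detect local symmetry from the spectra of geodesic spheres.

\subsection{Outline of proof for the main theorem}
\leavevmode

\emph{Step 1 (Algebraicity):} Along a geodesic, every scalar curvature invariant is an algebraic function of $\theta$ and its derivatives.

\emph{Step 2 (A homogeneous limit):} It follows that an invariant has bounded total variation along a great circle of a geodesic sphere, however large the radius. Passing to a limit twice makes all invariants constant, and Heber's theorem applies.

\emph{Step 3 (Linearization):} If $M$ has a symmetric limit without being symmetric, its curvature tensor approaches that of the limit from a nonzero direction $T$. A cubic invariant determined by $\theta$ gives a quadratic equation $Q(T)=0$.

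\emph{Step 4 (A second order obstruction):} The two-point identity, expanded to second order, forces $T$ to vanish on every complex, quaternionic or Cayley line.

\emph{Step 5 (Definiteness):} For such tensors, $Q(T)=0$ implies $T=0$.

\subsection{Organization of the paper}
\leavevmode

\noindent -- \textbf{Section \ref{sec1}:} Basic identities; algebraicity along geodesics.\\
-- \textbf{Section \ref{sec2}:} Construction of a homogeneous limit.\\
-- \textbf{Section \ref{sec3}:} The second order obstruction.\\
-- \textbf{Section \ref{sec4}:} Proof of the main theorem.\\
-- \textbf{Section \ref{sec5}:} Proofs of the applications.\\
-- \textbf{Section \ref{sec6}:} Appendix: the facts we use on homogeneous spaces.

\section{Jacobi fields and the volume density}\label{sec1}

In Sections \ref{sec1}, \ref{sec2} and \ref{sec4}, $M$ is a simply connected, noncompact harmonic manifold.

\subsection{Classical facts}
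Our sign convention is that $R_{ijij}$ is a sectional curvature, and $|R|^2=\sum R_{ijkl}^2$. For a unit vector $v$, let $R_v(t)$ be the Jacobi operator along $\exp(tv)$, written in a parallel orthonormal frame of the normal bundle. Let $A(s,t)$ solve
$$\partial_t^2A+R_v(t)A=0,\qquad A(s,s)=0,\qquad \partial_tA(s,s)=I.$$
The following facts can be found in \cite[Chapter 6]{Bes78} and \cite{Nik05}.
\begin{itemize}
\item $M$ is Einstein, hence real analytic, and each $\exp_x$ is a diffeomorphism.
\item For every $v$ and all $s,t\in\R$,
\begin{equation}\label{twopoint}
\det A(s,t)=\theta(t-s).
\end{equation}
\item $\theta$ is an exponential polynomial: its derivatives span a finite dimensional space, which therefore contains its translates.
\item The numbers $\lambda=\tr R_v$, $H=\tr R_v^2$ and $L=\tr\big(32R_v^3-9(R_v')^2\big)$ depend only on $\theta$.
\end{itemize}

An algebraic curvature tensor $T$ acts on matrices by the two self-adjoint operators
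$$(\hat Th)_{ij}=\sum T_{ijkl}h_{kl},\qquad (\mathring Th)_{ij}=\sum T_{ikjl}h_{kl}.$$
The operator $\mathring T$ commutes with transposition, and it equals $\frac12\hat T$ on skew matrices. Define symmetric trilinear forms
$$\hat C(T_1,T_2,T_3)=\tr(\hat T_1\hat T_2\hat T_3),\qquad \mathring C(T_1,T_2,T_3)=\tr(\mathring T_1\mathring T_2\mathring T_3),$$
and abbreviate $\hat C(R,R,R)$ to $\hat C(R)$, and likewise for other trilinear forms. On an Einstein manifold with constant $\lambda$, the Lichnerowicz formula reads
\begin{equation}\label{lich}
\langle\Delta R,T\rangle=2\lambda\langle R,T\rangle-\hat C(R,R,T)-4\mathring C(R,R,T).
\end{equation}
On a harmonic manifold, one has at every point \cite[Section 2]{AMS12}
\begin{align}
|R|^2&=\tfrac23 n\big((n+2)H-\lambda^2\big),\label{id1}\\
n(n+2)(n+4)L&=32\big(n\lambda^3+\tfrac92\lambda|R|^2+\tfrac72\hat C(R)-\mathring C(R)\big)-27|\nabla R|^2,\label{id2}\\
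|\nabla R|^2&=\hat C(R)+4\mathring C(R)-2\lambda|R|^2.\label{id3}
\end{align}
Set
$$C:=17\hat C-28\mathring C.$$
Eliminating $|\nabla R|^2$ between (\ref{id2}) and (\ref{id3}) gives:

\begin{lem}\label{constants}
The quantities $\lambda$, $|R|^2$ and $C(R)$ are constants determined by $\theta$.
\end{lem}

Since $M$ is Einstein with bounded curvature and infinite injectivity radius, elliptic estimates bound all the tensors $\nabla^kR$. The Cheeger--Gromov theorem then provides the limits described in the Introduction. They have infinite injectivity radius and satisfy (\ref{twopoint}). A limit of a limit of $M$ is a limit of $M$.

\subsection{Algebraicity along a geodesic}
Fix $v$, put $A(t)=A(0,t)$, and let $B(t)$ be the solution of the Jacobi equation with $B(0)=I$, $B'(0)=0$. For $t>0$, the matrix $X=A^{-1}B$ is symmetric and
\begin{equation}\label{Xprime}
X'=-(A^TA)^{-1}.
\end{equation}
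Comparing initial data, $A(s,t)=A(t)B(s)^T-B(t)A(s)^T$. Hence (\ref{twopoint}) becomes
\begin{equation}\label{detX}
\det\big(X(s)-X(t)\big)=\frac{\theta(t-s)}{\theta(s)\theta(t)},\qquad s,t>0.
\end{equation}
Differentiating (\ref{twopoint}) in $s$ at $s=0$ gives $\tr X=\theta'/\theta$, so that
\begin{equation}\label{HS}
|A(t)^{-1}|^2=-(\theta'/\theta)'(t),
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm.

Let $\mathcal E$ be the unital real algebra generated by $\theta$ and its derivatives. Call an analytic function on $(0,\infty)$ \emph{$\theta$-algebraic} if it is a root of a nonzero polynomial with coefficients in $\mathcal E$.

\begin{prop}\label{algebraic}
The entries of $X$ are $\theta$-algebraic.
\end{prop}

\begin{proof}
Let $\mathcal Y$ be the Zariski closure of the curve $X$ in the space of real symmetric matrices. It is irreducible since $X$ is analytic, and its function field is the field generated by the entries of $X$. For $s>0$, consider the polynomial $f_s(Z)=\det(X(s)-Z)$. By (\ref{detX}), $f_s\circ X$ lies in the fraction field of $\mathcal E$. It is therefore enough to find $\dim\mathcal Y$ algebraically independent functions among the $f_s|_{\mathcal Y}$. For this we show that their differentials span the cotangent space at a nonsingular point.

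Choose $t$ such that $X(t)$ is a nonsingular point of $\mathcal Y$, with tangent space $\mathcal T$. Suppose that $Y\in\mathcal T$ is annihilated by every $df_s$. Then the polynomial
$$Z\longmapsto\tr\big(Y\adj(Z-X(t))\big)$$
vanishes at $Z=X(s)$ for all $s$, and hence on $\mathcal Y$. It is homogeneous in $Z-X(t)$, and $\mathcal Y$ is a manifold near $X(t)$. Consequently $\tr(Y\adj W)=0$ for all $W\in\mathcal T$.

By (\ref{Xprime}), $\mathcal T$ contains the positive definite matrix $N=-X'(t)$. Thus $\tr(Y(N+\sigma Y)^{-1})=0$ for small $\sigma$. The derivative at $\sigma=0$ is $-|N^{-1/2}YN^{-1/2}|^2$, so $Y=0$.
\end{proof}

\section{Homogeneous limits}\label{sec2}

An \emph{invariant} is a function obtained as a complete contraction of a tensor product of covariant derivatives $\nabla^kR$, $k\geq0$. There are countably many invariants. Each is analytic on $M$ and bounded together with its gradient.

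\subsection{Variation along great circles}
Fix a vector space basis $e_1,e_2,\dots$ of $\mathcal E$.

\begin{lem}\label{family}
Let $U$ be a connected analytic manifold and let $f$ be analytic on $U\times(0,\infty)$. The following are equivalent:
\begin{enumerate}
\item $f(u,\cdot)$ is $\theta$-algebraic for every $u\in U$;
\item there is a finite relation $\sum_{\alpha,k}c_{\alpha k}(u)e_\alpha(t)f(u,t)^k=0$, where the $c_{\alpha k}$ are analytic and not all identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_d$ be the set of $u$ for which the functions $e_\alpha f(u,\cdot)^k$, with $1\leq\alpha\leq d$ and $0\leq k\leq d$, are linearly dependent. It is the common zero set of the determinants obtained by evaluating these functions at finitely many times. So $U_d$ is closed, and it is either nowhere dense or equal to $U$.

If (2) holds, some $U_d$ has nonempty interior, which gives (1). If (1) holds, some $U_d$ equals $U$ by Baire's theorem. Among the minors of the evaluation matrices which are not identically zero on $U$, take one of maximal size. Border it with one more function and with a variable time $t$. The resulting determinant vanishes identically, and its expansion along the row of $t$ is a relation as in (2).
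\end{proof}

\begin{prop}\label{BV}
Let $\mathcal I$ be an invariant, $x\in M$, and $c:\R/2\pi\mathbb Z\to S_xM$ a great circle of the unit tangent sphere. Then
$$\sup_{t>0}\ \Var\big(\sigma\mapsto\mathcal I(\exp_x(t\,c(\sigma)))\big)<\infty.$$
\end{prop}

\begin{proof}
Let $U\subset S_xM$ be a coordinate ball, with an analytic choice of orthonormal frame of $v^\perp$. Condition (2) of Lemma \ref{family} says that $f$ is algebraic over the ring generated by $\mathcal E$ and the analytic functions on $U$. This ring is stable under partial derivatives. So the class of functions satisfying (2) is stable under sums, products, partial derivatives, and division by nowhere vanishing members.

By Proposition \ref{algebraic}, this class contains the entries of $X(v,t)$. By (\ref{Xprime}), it contains the coefficients of the metric in polar coordinates, and therefore the function $\mathcal I(\exp_x(tv))$. Hence this function is $\theta$-algebraic in $t$ for every $v$.

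Now apply Lemma \ref{family} on the circle, to $f(\sigma,t)=\mathcal I(\exp_x(t\,c(\sigma)))$. Every solution $\sigma$ of $f(\sigma,t)=y$ is a zero of
$$g_{t,y}(\sigma)=\sum c_{\alpha k}(\sigma)e_\alpha(t)y^k.$$
These functions lie in a fixed finite dimensional space of analytic functions on the circle. By compactness of its unit sphere and Hurwitz's theorem, there is $N$ such that every nonzero member of this space has at most $N$ zeros.

For $t$ outside a discrete set, $g_{t,y}\not\equiv0$ for all but finitely many $y$. For such $t$, the Banach indicatrix formula gives
$$\Var f(\cdot,t)=\int_\R\#\{\sigma:f(\sigma,t)=y\}\,dy\leq2N\sup|\mathcal I|.$$
The bound extends to all $t>0$ by continuity.
\end{proof}

\subsection{Passing to the limit twice}

\begin{lem}\label{horo}
Some limit $M'$ of $M$ carries a smooth function $b$ with $|\nabla b|=1$, such that every invariant of $M'$ is a function of $b$.
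\end{lem}

\begin{proof}
Fix $x\in M$ and let $r=\dist(x,\cdot)$. By (\ref{HS}), $\theta'/\theta$ is decreasing. It stays nonnegative, since $M$ has infinite volume. So $a(t):=|A(t)^{-1}|$, which does not depend on $v$, is square integrable at infinity.

Let $\mathcal I$ be an invariant, let $u$ be the norm of the component of $\nabla\mathcal I$ orthogonal to $\nabla r$, and put $f_t(v)=\mathcal I(\exp_x(tv))$. Then $u(\exp_x(tv))\leq a(t)|d_vf_t|$.

Let $\Sigma$ be the unit tangent bundle of $S_xM$, with its invariant probability measure. For $w\in\Sigma$, let $V(w)<\infty$ be the supremum in Proposition \ref{BV} for the great circle tangent to $w$. Averaging along great circles,
$$\int_\tau^{\tau+1}\!\!\int_\Sigma\min\{1,a(t)|df_t(w)|\}\,dw\,dt\leq\int_\Sigma\min\Big\{1,\frac{V(w)}{2\pi}\int_\tau^{\tau+1}a\Big\}\,dw.$$
The right side tends to $0$ as $\tau\to\infty$, by dominated convergence. At each $v$, a fixed proportion of the unit vectors $w$ satisfy $|df_t(w)|\geq\frac12|d_vf_t|$. Since $u$ is bounded, we obtain
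\begin{equation}\label{mean}
\lim_{\tau\to\infty}\int_\tau^{\tau+1}\!\!\int_{S_xM}u(\exp_x(tv))\,dv\,dt=0.
\end{equation}

All balls of radius $\rho$ have the same volume $V_\rho$, so
$$\int_{\{\tau\leq r\leq\tau+1\}}\Big(\int_{B(y,\rho)}u\Big)dy\leq V_\rho\int_{\{\tau-\rho\leq r\leq\tau+1+\rho\}}u.$$
As $\theta'/\theta$ is bounded at infinity, (\ref{mean}) shows that the right side is $o(\Vol\{\tau\leq r\leq\tau+1\})$. Enumerate the invariants, with corresponding functions $u_1,u_2,\dots$. We can thus choose points $y_j$ with $r(y_j)\geq2j$ and $\int_{B(y_j,j)}(u_1+\dots+u_j)\leq1/j$.

Let $M'$ be a limit of $(M,y_j)$. The functions $r-r(y_j)$ have unit gradient, and their Laplacians $(\theta'/\theta)(r)$ converge uniformly on $B(y_j,j)$ to a constant. By elliptic estimates, a subsequence converges locally in $C^1$ to a smooth function $b$ with $|\nabla b|=1$. By the choice of $y_j$, the gradient of every invariant of $M'$ is proportional to $\nabla b$. The flow of $\nabla b$ identifies $M'$ with $b^{-1}(0)\times\R$, so the level sets of $b$ are connected. The lemma follows.
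\end{proof}

\begin{prop}\label{homogeneous}
Some limit of $M$ is homogeneous.
\end{prop}

\begin{proof}
Take $M'$ and $b$ from Lemma \ref{horo}, and write an invariant of $M'$ as $\Phi(b)$. Choose $x\in b^{-1}(0)$ and a great circle $c$ through $\pm\nabla b(x)$. Gradient lines of $b$ are geodesics, so $\sigma\mapsto b(\exp_x(t\,c(\sigma)))$ is a continuous function taking both values $t$ and $-t$. Proposition \ref{BV}, applied to $M'$, therefore bounds the variation of $\Phi$ on $[-t,t]$ independently of $t$. In particular, $\Phi$ has a limit at $+\infty$.

Take a limit $M''$ of $M'$ along points where $b\to+\infty$. All invariants of $M''$ are constant, so it is homogeneous by Theorem \ref{PTV}.
\end{proof}

\section{A second order obstruction along geodesics}\label{sec3}

Let $p,q\geq1$ and $\Lambda=\diag(I_p,2I_q)$. The Jacobi equation of a rank one symmetric space with curvature ranging over $[-4,-1]$ has the form $J''=\Lambda^2J$. To first order, (\ref{twopoint}) only constrains the traces of the two diagonal blocks of a perturbation. At second order it kills an entire block.

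\begin{prop}\label{block}
Let $0<\varepsilon_j\to0$, and let $E_j$ be continuous symmetric matrix functions on $[-1,1]$ which converge uniformly to $E$. Suppose that for each $j$, the equation $J''=(\Lambda^2+\varepsilon_jE_j)J$ has the same determinants $\det A(s,t)$ as the equation $J''=\Lambda^2J$. Then the lower right $q\times q$ block $E_{22}$ of $E$ is zero.
\end{prop}

\begin{proof}
\textbf{A functional equation.}
Let $J_j$ be the solution with the same initial data at $0$ as $\Lambda^{-1/2}e^{-\Lambda t}$. It is invertible on $[-1,1]$ for large $j$. Set
$$\ell_j(t)=I+2\int_0^t(J_j^TJ_j)^{-1}.$$
By reduction of order, the corresponding two-point solution is
$$A_j(s,t)=\tfrac12J_j(t)\big(\ell_j(t)-\ell_j(s)\big)J_j(s)^T.$$
We use the variables $z=e^{2t}$ and $w=e^{2s}$, which range over $\Omega=[e^{-2},e^2]$, and we write $[f]=f(z)-f(w)$. Then $\ell_j=\diag(zI_p,z^2I_q)+\varepsilon_jL_j$, where $L_j$ converges in $C^1$ to a matrix
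$$\begin{pmatrix}F&G\\G^T&K\end{pmatrix}.$$
With $D=\diag\big((z-w)I_p,(z^2-w^2)I_q\big)$, the hypothesis gives functions $a_j$ such that, for $z\neq w$,
\begin{equation}\label{logdet}
\log\det\big(I+\varepsilon_jD^{-1}[L_j]\big)=a_j(z)+a_j(w).
\end{equation}

Let $\mathcal P_d$ be the space of functions on $\Omega^2$ of the form $\sum_{i=0}^d\big(f_i(z)w^i+g_i(w)z^i\big)$. Fix $d+1$ nodes in $\Omega$, and let $\Pi_z,\Pi_w$ denote Lagrange interpolation in $z$ and in $w$. A function $\Psi$ lies in $\mathcal P_d$ exactly when
\begin{equation}\label{interp}
\Psi=\Pi_z\Psi+\Pi_w\Psi-\Pi_z\Pi_w\Psi.
\end{equation}
So $\mathcal P_d$ is closed under pointwise limits, and if $\Psi$ is continuous, the $f_i,g_i$ can be taken continuous.

Multiply (\ref{logdet}) by $z^2-w^2$ and expand the logarithm. The right side and the term of first order in $\varepsilon_j$ belong to $\mathcal P_2$. Dividing by $\varepsilon_j^2$ and passing to the limit, we find that
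$$\Psi:=\frac{(z+w)^2|[F]|^2+2(z+w)|[G]|^2+|[K]|^2}{z^2-w^2}$$
belongs to $\mathcal P_2$, once extended continuously by $0$ on the diagonal. Expanding the squares in the numerator, we deduce that
\begin{equation}\label{Gamma}
\Gamma:=(z+w)^2\langle F(z),F(w)\rangle+2(z+w)\langle G(z),G(w)\rangle+\langle K(z),K(w)\rangle
\end{equation}
belongs to $\mathcal P_4$.

\textbf{$F,G,K$ are rational.}
The $\R[z]$-module $C^0(\Omega)$ is torsion free, so it embeds in a vector space over $\R(z)$. If some entry of $F,G,K$ is not rational, there is an $\R[z]$-linear map $\pi:C^0(\Omega)\to\R(z)$ which kills $1$ but not that entry. The relation $\Gamma\in\mathcal P_4$ is an identity in $C^0(\Omega)\otimes_\R C^0(\Omega)$. Apply $\pi\otimes\pi$ to it and set $w=z$:
$$4z^2|\pi F|^2+4z|\pi G|^2+|\pi K|^2=0.$$
For $z>0$ all terms are nonnegative, which is a contradiction.

\textbf{$K$ is even.}
By (\ref{interp}), the rational function $\Psi$ has a denominator of the form $d_1(z)d_2(w)$. So $(z^2-w^2)\Psi$ vanishes along $w=-z$. This says that $|K(z)-K(-z)|^2=0$ for generic real $z$.

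\textbf{$K$ is a polynomial.}
Otherwise, being even, $K$ has a pole $z_0\in\mathbb C$ with $\operatorname{Re}z_0\geq0$. Expand $\Gamma$ in powers of $\zeta=z-z_0$ and $\omega=w-\bar z_0$. Since $\Gamma\in\mathcal P_4$, no monomial has both exponents negative. Let $F_k,G_k,K_k$ be the coefficients of $\zeta^{-k}$ in $F,G,K$. The corresponding coefficients at $\bar z_0$ are their complex conjugates.

If $\operatorname{Re}z_0>0$, let $k\geq1$ be the largest of the three pole orders. The coefficient of $(\zeta\omega)^{-k}$ in $\Gamma$ is
$$4(\operatorname{Re}z_0)^2|F_k|^2+4(\operatorname{Re}z_0)|G_k|^2+|K_k|^2>0,$$
which is impossible.

If $\operatorname{Re}z_0=0$, then $z+w=\zeta+\omega$. Consider the lowest total degree occurring in any of the three summands of (\ref{Gamma}). It is at most $-2$. If it is odd, it equals $1-2k$ with $k\geq2$, and $\zeta^{1-k}\omega^{-k}$ has coefficient $2|G_k|^2>0$. If it is even, it equals $-2k$ with $k\geq1$, and $(\zeta\omega)^{-k}$ has coefficient $2|F_{k+1}|^2+|K_k|^2>0$. Both cases are impossible.

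\textbf{$K$ has degree at most $4$.}
Expand at infinity, and now let $F_k,G_k,K_k$ be the coefficients of $z^k$. No monomial of $\Gamma$ has both exponents at least $5$. Suppose that $\deg K\geq5$, and consider the highest total degree occurring in any of the three summands. If it is $2k+1$, then $k\geq5$ and $z^{k+1}w^k$ has coefficient $2|G_k|^2>0$. If it is $2k$, then $k\geq5$ and $(zw)^k$ has coefficient $2|F_{k-1}|^2+|K_k|^2>0$. Again both cases are impossible.

\textbf{Conclusion.}
As a function of $t$, $K$ is thus a combination of $1,e^{4t},e^{8t}$ with matrix coefficients. Write the lower right block of $J_j$ as $2^{-1/2}e^{-2t}(I+\varepsilon_jY+o(\varepsilon_j))$. Linearizing the Jacobi equation and the definition of $\ell_j$ gives
$$Y''-4Y'=E_{22},\qquad \frac{dK}{dt}=-4e^{4t}(Y+Y^T).$$
So $Y+Y^T$ is a combination of $1$ and $e^{4t}$, and $2E_{22}=(Y+Y^T)''-4(Y+Y^T)'=0$.
\end{proof}

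\section{From symmetric limits to symmetric spaces}\label{sec4}

\subsection{The model tensors}
Let $R_0$ be the curvature tensor on $\R^n$ of $\mathbb CP^m$, $\mathbb HP^m$ ($m\geq2$) or $\mathbb OP^2$, with sectional curvatures ranging over $[1,4]$. Its Jacobi operators have the eigenvalue $4$ with multiplicity $q=1,3,7$ respectively. The span of a unit vector and of this eigenspace is called a \emph{line}. The Einstein constant is $\lambda_0=n-1+3q$.

For a symmetric matrix $P$ and a skew matrix $J$, put
$$(R_P)_{ijkl}=P_{ik}P_{jl}-P_{il}P_{jk},\qquad (R_J)_{ijkl}=J_{ik}J_{jl}-J_{il}J_{jk}+2J_{ij}J_{kl}.$$
We use the standard descriptions of $R_0$.
\begin{itemize}
\item If $q=1$ or $3$, then $R_0=R_I+\sum_{a=1}^qR_{P_a}$. The $P_a$ are anticommuting orthogonal complex structures, with $P_1P_2=P_3$ if $q=3$. The line of $v$ is spanned by $v$ and the $P_av$.
\item If $q=7$, then $n=16$ and $R_0=3R_I+\sum_{a=1}^9R_{P_a}$. The $P_a$ are anticommuting symmetric involutions. The lines are the eigenspaces of the unit combinations of the $P_a$.
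\end{itemize}
Here a \emph{unit combination} is a matrix $\sum c_aP_a$ with $\sum c_a^2=1$.

Write $\kappa_P(h)=PhP^T$. For $q=7$, the space of matrices is the orthogonal sum $W_0\oplus\dots\oplus W_4$, where $W_k$ is spanned by products of $k$ distinct $P_a$. The skew matrices form $W_2\oplus W_3$, and
\begin{equation}\label{cliff}
\textstyle\sum_a\kappa_{P_a}=(-1)^k(9-2k)\quad\text{on }W_k.
\end{equation}

\begin{lem}\label{critical}
For algebraic curvature tensors $T$ with zero Ricci contraction, $\hat C(R_0,R_0,T)$ and $\mathring C(R_0,R_0,T)$ are fixed multiples of $\langle R_0,T\rangle$. Moreover
$$C(R_0,R_0,T)=2\mu\langle R_0,T\rangle,\qquad \mu=\begin{cases}9n+66&\text{if }q=1,\\9n-24&\text{if }q=3,\\-60&\text{if }q=7.\end{cases}$$
\end{lem}

\begin{proof}
For $q=1,3$, we have $\hat R_0=2+2\sum\kappa_{P_a}+2\sum P_a\otimes P_a$ on skew matrices. The operator $1+\sum\kappa_{P_a}$ is $q+1$ times the projection onto the matrices commuting with all the $P_a$. Hence
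$$\hat R_0^2=\begin{cases}4\hat R_0+(4n+8)P_1\otimes P_1&\text{if }q=1,\\8\hat R_0+(4n-16)\sum P_a\otimes P_a&\text{if }q=3.\end{cases}$$
The Bianchi identity and $\langle R_I,T\rangle=0$ give $\sum\langle\hat TP_a,P_a\rangle=\frac13\langle R_0,T\rangle$. For $q=7$, the operator $\hat R_0=6+2\sum\kappa_{P_a}$ on skew matrices has eigenvalues $16$ and $0$, by (\ref{cliff}).

Thus $\hat C(R_0,R_0,T)=\beta\langle R_0,T\rangle$, with $\beta=\frac{4n+20}3$, $\frac{4n+8}3$, $16$ respectively. Since $R_0$ is parallel, (\ref{lich}) gives $4\mathring C(R_0,R_0,T)=(2\lambda_0-\beta)\langle R_0,T\rangle$. Therefore $\mu=12\beta-7\lambda_0$.
\end{proof}

\subsection{A definite quadratic form}
Let $\mathcal O$ be the $O(n)$-orbit of $R_0$, and set
$$Q(T)=C(R_0,T,T)-\mu|T|^2.$$

\begin{prop}\label{definite}
Let $T\neq0$ be an algebraic curvature tensor with zero Ricci contraction. Suppose that $T$ is orthogonal to $T_{R_0}\mathcal O$, and that $T(v,w,v,w)=0$ whenever $v,w$ lie in a common line. Then $Q(T)\neq0$.
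\end{prop}

\begin{proof}
Normalize $|T|=1$.

\textbf{The matrices $\eta_a=\mathring TP_a$ vanish.}
Let $P$ be a unit combination and $\eta=\mathring TP$. We first check that $\eta$ anticommutes with $P$.

If $q=1,3$, take the Laplacian in $v$ of the identity $T(v,Pv,v,Pv)=0$. Two of the six contractions are Ricci contractions. By the Bianchi identity, the other four add up to $3\sum_iT(e_i,Pe_i,v,Pv)$, for an orthonormal basis $(e_i)$. So $\langle\eta v,Pv\rangle=0$ for all $v$, which means $\eta P+P\eta=0$.

If $q=7$, choose the basis $(e_i)$ to consist of eigenvectors of $P$, and let $v$ lie in one eigenspace. The sum of $T(v,e_i,v,e_i)$ over that eigenspace is zero by hypothesis. The sum over the other one is then zero too, since the Ricci contraction vanishes. So $\langle\eta v,v\rangle=0$, and the symmetric matrix $\eta$ exchanges the two eigenspaces.

By polarization, the matrices $P_a+s\eta_a$ satisfy the Clifford relations modulo $s^2$. This is a first order deformation of a representation of a finite group, so it is trivial: $\eta_a=[\xi,P_a]$ for one matrix $\xi$. Transposing these equations shows that $\xi$ may be replaced by its skew part.

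Now $\langle T,R_P\rangle=2\langle\mathring TP,P\rangle$ for symmetric $P$, and $\langle T,R_P\rangle=6\langle\mathring TP,P\rangle$ for skew $P$. So the derivative of $\langle T,e^{s\xi}\cdot R_0\rangle$ at $s=0$ is a positive multiple of $\sum|\eta_a|^2$. It is zero by hypothesis, which proves the claim.

\textbf{A formula for $Q$.}
For $P=I$ or $P=P_a$, put
$$x_P=\langle T(P\cdot,P\cdot,\cdot,\cdot),T\rangle,\qquad y_P=\langle T(P\cdot,\cdot,P\cdot,\cdot),T\rangle.$$
Then $\tr(\kappa_P\hat T^2)=x_P$ and $\tr(\kappa_P\mathring T^2)=y_P$. The skew matrices contribute $x_P/4$ to the second trace. So if $\tau$ denotes transposition, $\tr(\tau\kappa_P\mathring T^2)=y_P-x_P/2$. Directly from the definitions,
$$\mathring R_P=\begin{cases}P\otimes P-\tau\kappa_P&\text{if $P$ is symmetric},\\P\otimes P+\tau\kappa_P+2\kappa_P&\text{if $P$ is skew}.\end{cases}$$
Since $\mathring TP=0$, the terms $P\otimes P$ do not contribute, and $\hat C(R_P,T,T)=2x_P$ in both cases. Therefore
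\begin{equation}\label{CP}
C(R_P,T,T)=\begin{cases}20x_P+28y_P&\text{if $P$ is symmetric},\\48x_P-84y_P&\text{if $P$ is skew}.\end{cases}
\end{equation}
In particular, $C(R_I,T,T)=48$.

\textbf{The case $q=7$.}
Let $x=\sum x_{P_a}$ and $y=\sum y_{P_a}$. By (\ref{cliff}), $x\geq-3$. The operator $\mathring T$ kills $W_0\oplus W_1$, and the trace of $\mathring T^2$ on symmetric matrices is $3/4$. So (\ref{cliff}) also gives $y=\frac34+\frac x4$, and
$$Q(T)=144+20x+28y+60=225+27x\geq144.$$

\textbf{The cases $q=1,3$.}
Fix $P=P_a$. Under the circle action $e^{sP}$, decompose $T=T_0+T_2+T_4$ into real curvature tensors of weights $0,\pm2,\pm4$. The quantities $x_P,y_P$ are sums of contributions $x_k,y_k$ from the $T_k$. The square of the generator of the action multiplies $T_k$ by $-k^2$. Expanding this square gives
$$x_k+2y_k=\big(1-\tfrac{k^2}4\big)|T_k|^2.$$
We compute each $x_k$.
\begin{itemize}
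\item $T_4$ has type $(4,0)+(0,4)$, so $x_4=-|T_4|^2$.
\item We have $T_2(P\cdot,P\cdot,\cdot,\cdot)=-T_2(\cdot,\cdot,P\cdot,P\cdot)$, so $x_2=0$ by pair symmetry.
\item $T_0$ has zero holomorphic sectional curvature. By polarization and pair symmetry, $T_0(Z,\bar W,Z',\bar W')$ is skew in $Z,Z'$ and in $W,W'$, for vectors of type $(1,0)$. The Bianchi identity then gives $T_0(Z,Z',\bar W,\bar W')=2T_0(Z,\bar W,Z',\bar W')$. Of the six placements of the two conjugate arguments, the four with a mixed first pair have the same squared norm $\nu$, and the other two have squared norm $4\nu$. So $|T_0|^2=12\nu$ and $x_0=4\nu-8\nu=-\frac13|T_0|^2$.
\end{itemize}
Substituting in (\ref{CP}),
\begin{equation}\label{weights}
C(R_P,T,T)=36|T_4|^2-72|T_0|^2.
\end{equation}
For $q=1$, this gives $Q(T)\leq48+36-(9n+66)=18-9n<0$, as $n\geq4$.

For $q=3$, we claim that $T_4=0$ for each $a$. Take $a=1$. For one choice of sign, $N=P_2\pm iP_3$ kills the vectors of type $(1,0)$ and maps those of type $(0,1)$ onto them. The identity $T(v,Nv,v,Nv)=0$ holds for complex $v$, by complexifying the hypothesis. Put $v=Z+s\bar Y$ and $W=N\bar Y$. The coefficient of $s^2$ gives $T(Z,W,Z,W)=0$ for all $Z,W$ of type $(1,0)$, which proves the claim.

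By (\ref{weights}), $Q(T)\leq48-(9n-24)=72-9n\leq0$, as $n\geq8$. Equality would force $T=T_2$ for each of $P_1,P_2,P_3$. Each $P_a$, viewed as an element of $O(n)$, would then send $T$ to $-T$. This contradicts $P_1P_2=P_3$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The second assertion follows from Proposition \ref{homogeneous} and Theorem \ref{heber}. For the first, suppose that $(M,x_j)$ converges to a symmetric space $S$. By Theorem \ref{heber}, $S$ is flat or has rank one.

The numbers $\tr R_v$ and $\tr R_v^2$ are the same on $M$ and $S$. If $S$ has constant curvature, the equality case of the Cauchy--Schwarz inequality shows that $M$ has the same constant curvature, and we are done. Otherwise, after scaling, $S$ has curvature tensor $-R_0$, with $R_0$ as above.

For $x\in M$, let $\varepsilon(x)$ be the distance from $-R_x$ to $\mathcal O$. In a suitable orthonormal frame,
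$$-R_x=R_0+\delta,\qquad|\delta|=\varepsilon(x),\qquad\delta\perp T_{R_0}\mathcal O.$$
By Lemma \ref{constants}, $\delta$ has zero Ricci contraction and
\begin{equation}\label{constraints}
2\langle R_0,\delta\rangle=-|\delta|^2,\qquad C(R_0+\delta)=C(R_0).
\end{equation}
Expand (\ref{id3}) in $\delta$. The constant term vanishes because $S$ is symmetric. By Lemma \ref{critical} and (\ref{constraints}), the linear term is a multiple of $|\delta|^2$. Since $|\delta|\leq2|R_0|$, there is a constant $c$ such that
\begin{equation}\label{harnack}
|\nabla R|\leq c\,\varepsilon\quad\text{on }M.
\end{equation}
By Gr\"onwall's inequality, $\varepsilon(y)\leq e^{c\dist(x,y)}\varepsilon(x)$ for all $x,y$. If $\varepsilon$ vanishes somewhere, it thus vanishes everywhere, and $\nabla R=0$. Then $M$ and $S$ are simply connected symmetric spaces with the same curvature tensor, so they are isometric.

Suppose instead that $\varepsilon_j:=\varepsilon(x_j)>0$ for all $j$. We have $\varepsilon_j\to0$. Choose frames and tensors $\delta_j$ at $x_j$ as above, and pass to a subsequence so that $\delta_j/\varepsilon_j\to T$. The tensor $T$ has norm $1$ and zero Ricci contraction, and it is orthogonal to $T_{R_0}\mathcal O$. By Lemma \ref{critical} and (\ref{constraints}),
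$$0=C(R_0+\delta_j)-C(R_0)=3Q(\delta_j)+C(\delta_j).$$
Dividing by $\varepsilon_j^2$ gives $Q(T)=0$.

Fix a unit vector $v\in\R^n$, and follow the geodesic from $x_j$ with initial velocity $v$ in the chosen frame. In a parallel frame adapted to the eigenspaces of $R_0$, its Jacobi equation is
$$J''=(\Lambda^2+\varepsilon_jE_j)J,\qquad E_j(0)\longrightarrow T(v,\cdot,v,\cdot).$$
By (\ref{harnack}) and the Gr\"onwall bound, the $E_j$ are uniformly Lipschitz on $[-1,1]$, so a subsequence converges uniformly. Since $M$ and $S$ have the same density, Proposition \ref{block} applies. It shows that $T(v,w,v,w)=0$ for all $w$ in the line of $v$. As $v$ is arbitrary, this contradicts Proposition \ref{definite}.
\end{proof}

\section{Applications}\label{sec5}

In each statement we may pass to the universal cover, and Szab\'o's theorem \cite{Sza90} settles the case where it is compact. We therefore assume that $M$ is simply connected and noncompact. By Theorem \ref{main}, to prove that $M$ is flat or rank one symmetric, it suffices to rule out a nonsymmetric Damek--Ricci limit.

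\subsection{Dimensions}

\begin{proof}[Proof of Theorem \ref{app1}]
Limits have the same dimension as $M$, so no such limit exists when $n\notin\mathcal D$. This includes $n=6$, since $\min\mathcal D=7$. If $n\in\mathcal D$, a nonsymmetric Damek--Ricci space is a counterexample.
\end{proof}

\subsection{Negative curvature}

\begin{proof}[Proof of Theorem \ref{app2}]
A negative upper bound on the sectional curvature passes to limits. By Theorem \ref{dotti}, no nonsymmetric Damek--Ricci space satisfies such a bound.
\end{proof}

\subsection{K\"ahler manifolds and the volume density}

\begin{proof}[Proof of Theorem \ref{app3}]
We use the notation of the Appendix.

(1) Limits of $M$ are K\"ahler. Suppose that one of them is a Damek--Ricci space, with parallel complex structure $J$. Such a space is irreducible and not Ricci flat, so $\pm J$ are its only parallel orthogonal complex structures. Hence $J$ is left invariant.

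The left invariant form $\alpha=\langle JH_0,\cdot\rangle$ satisfies, for $Y\neq0$,
$$d\alpha(Y,JY)=\langle\nabla_YH_0,Y\rangle+\langle\nabla_{JY}H_0,JY\rangle<0.$$
So $d\alpha$ is nondegenerate, and its restriction to the hyperplane $\mathfrak n$ has a one dimensional kernel. This kernel contains $\mathfrak z$, because $d\alpha(Y,Y')=-\alpha([Y,Y'])$. Thus $q=1$ and the limit is symmetric. It follows that $M$ is flat or a K\"ahler rank one symmetric space, as required.

(2) The density of a Damek--Ricci space determines its scale and the pair $(p,q)$. A Damek--Ricci limit of $M$ would have $q=1$, or $(p,q)=(4,3)$, or $(p,q)=(8,7)$. In each case it is symmetric. So $M$ is a rank one symmetric space, and its density identifies it.
\end{proof}

\section{Appendix: About homogeneous harmonic manifolds}\label{sec6}

\subsection{Damek--Ricci spaces}
We refer to \cite{DR92,BTV95}. Let $\mathfrak z=\R^q$ with $q\geq1$, and let $\mathfrak v=\R^p$ be a nonzero orthogonal module over the Clifford algebra of $\mathfrak z$. The Clifford multiplication defines a two-step nilpotent Lie algebra $\mathfrak n=\mathfrak v\oplus\mathfrak z$ with center $\mathfrak z$. Adjoin a unit vector $H_0\perp\mathfrak n$ acting by $1$ on $\mathfrak v$ and by $2$ on $\mathfrak z$. The corresponding simply connected group, with its left invariant metric, is a \emph{Damek--Ricci space}.

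It is irreducible, Einstein with negative constant, and harmonic with density $\sinh^{p+q}t\,\cosh^qt$. The operator $\nabla H_0$ equals $0,-1,-2$ on $\R H_0,\mathfrak v,\mathfrak z$ respectively.

The possible values of $p$ are the positive multiples of $d(q)$, where
$$d(1),\dots,d(8)=2,4,4,8,8,8,8,16,\qquad d(q+8)=16\,d(q).$$
A nonsymmetric example with given $(p,q)$ exists unless $q=1$ or $(p,q)\in\{(4,3),(8,7)\}$. Therefore
$$\mathcal D=\big\{p+q+1:\ q\geq2,\ p\in d(q)\mathbb Z_{>0},\ (p,q)\neq(4,3),(8,7)\big\}.$$
Since $d(q)$ is a power of $2$ larger than $q$, no number $2^k+1$ or $2^k+2$ belongs to $\mathcal D$.

\subsection{Homogeneity and classification}

\begin{thm}[Pr\"ufer--Tricerri--Vanhecke \cite{PTV96}, Singer \cite{Sin60}]\label{PTV}
A complete, simply connected Riemannian manifold whose scalar curvature invariants of all orders are constant is homogeneous.
\end{thm}

\begin{thm}[Heber \cite{Heb06}]\label{heber}
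A simply connected homogeneous harmonic manifold is flat, a rank one symmetric space, or, up to scaling, a nonsymmetric Damek--Ricci space.
\end{thm}

\begin{thm}[Dotti \cite{Dot97}]\label{dotti}
A Damek--Ricci space with negative sectional curvature is symmetric.
\end{thm}

\end{document}
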